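# Valleys are shallower than Sinai's in dimension two and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** A recurrent one-dimensional random walk in random environment meets valleys of depth $\sqrt r$ within distance $r$, and so travels only $(\log n)^2$ in $n$ steps. We prove that this behavior occurs for no uniformly elliptic i.i.d. environment on $\mathbb Z^d$, $d\ge2$, however strong the disorder. The valley around the origin has depth $o(\sqrt r)$, and the maximal displacement divided by $(\log n)^2$ is not tight. For isotropic environments, all valleys have depth at most $r^{1/2-\varepsilon}$ and the walk travels at least $(\log n)^{2+\varepsilon}$, almost surely. One ingredient is a Harris inequality: in any independent environment, quenched harmonic functions are positively associated.

## 1. Introduction

Let $\omega=(\omega_x)_{x\in\mathbb Z^d}$ be i.i.d. probability vectors indexed by the $2d$ unit vectors, with law $P$ and expectation $E$. Under $P^x_\omega$, the random walk in random environment $(X_n)$ starts at $x$ and steps from $y$ to $y+e$ with probability $\omega_y(e)$. We write $\mathbb P,\mathbb E$ when the environment is averaged as well, the walk then starting at $0$. We assume that for some $\kappa>0$,
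$$P(\omega_0(e)\ge\kappa\text{ for all }e)=1.\tag{1.1}$$
One of the results also uses a symmetry condition:
$$\text{the law of }\omega_0\text{ is invariant under a group }\mathcal G\text{ of linear isometries of }\mathbb Z^d\text{ acting irreducibly on }\mathbb R^d.\tag{1.2}$$
The usual isotropy assumption is the case where $\mathcal G$ consists of all signed permutations.

Let $T(A)=\inf\{n\ge0:X_n\in A\}$ and $T^+(A)=\inf\{n\ge1:X_n\in A\}$. Let $\xi(n,x)$ be the number of visits to $x$ up to time $n$. Write $B(x,r)$ for the closed Euclidean lattice ball, and $B_r=B(0,r)$. For $d\ge2$ there is in general no potential, so we define the *depth* of a site $x$ in a finite set $U$ by
$$H_U(x)=-\log P^x_\omega\big(T(U^c)<T^+(x)\big).$$
Thus $e^{H_U(x)}$ is the expected local time at $x$ before leaving $U$, for the walk started at $x$. Put
$$H(r)=H_{B_r}(0),\qquad H^*(r)=\max_{x\in B_r}H_{B_r}(x).$$

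For a recurrent, non-deterministic environment on $\mathbb Z$, both quantities are of order $\sqrt r$. This underlies the $(\log n)^2$ law of Sinai [16], the localization theorem of Golosov [8], and the results on valleys and local times in [4] and [7].

Marinari, Parisi, Ruelle and Windey [13] raised the possibility of the same slowdown in higher dimensions. With dependent environments it does occur (Durrett [5]), and subdiffusivity is possible even with exponentially decaying correlations (Bramson and Durrett [2]). For i.i.d. environments, the weak disorder expansions of Luck [12] and Fisher [6] predict that it does not. Rigorous results cover, among other cases, balanced environments [11], small isotropic perturbations of simple random walk in $d\ge3$ [3, 1], Dirichlet environments [15], and directionally transient walks [14]. For a general law, even an isotropic one, I know of no published improvement on the bound $H^*(r)=O(r)$ given by (1.1).

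**Theorem 1.1.** *Let $d\ge2$ and assume (1.1). Then*

(a) *$H(r)/\sqrt r\to0$ in $P$-probability;*

(b) *the variables $(\log n)^{-2}\max_{k\le n}|X_k|$, $n\ge2$, are not tight under $\mathbb P$.*

**Theorem 1.2.** *For each $d\ge2$ there is $\varepsilon=\varepsilon(d)>0$ such that under (1.1) and (1.2), almost surely for all large $r$ and $n$,*
$$H^*(r)\le r^{1/2-\varepsilon},\qquad \max_{k\le n}|X_k|\ge(\log n)^{2+\varepsilon}.$$
*Moreover, $\sup_x\mathbb E\,\xi(n,x)\le C(d,\kappa)\,n(\log n)^{-d(2+\varepsilon)}$ for $n\ge2$.*

These theorems exclude Sinai's scaling, but they fall well short of the expected diffusive behavior. They give neither a polynomial lower bound on the displacement nor transience for $d\ge3$.

The proofs use the following correlation inequality, which needs no ellipticity.

**Theorem 1.3.** *Let the $\omega_x$ be independent, with arbitrary laws. Let $U$ be finite, let $f\ge0$ be a bounded deterministic function on $U^c$, and put $u(x)=E^x_\omega[f(X_{T(U^c)});T(U^c)<\infty]$. Then $\mathrm{Cov}(\Phi(u),\Psi(u))\ge0$ for all bounded, measurable, non-decreasing $\Phi,\Psi:\mathbb R^U\to\mathbb R$.*

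The function $u$ is not monotone in $\omega$ in any evident sense. It has, however, the same law as the solution of a nonlinear equation that is monotone in independent uniform variables. For $\{0,1\}$-valued systems, a related representation is the equivalence of cascade and threshold models of Kempe, Kleinberg and Tardos [10].

Here is why the dimension matters. Take two valleys of diameter $r$ and depth $h$, and fill them up to levels $t,t'\le h$. The filled regions are independent as long as they are disjoint. There is essentially only one pair of levels at which each is about to spill into the other. Now slide one valley through $O(r)$ positions. For each of the $h^2$ pairs of levels, the gap between the regions takes every value $g\le r$. If regions at distance $g$ spill into each other with probability $\psi(g)$, we obtain
$$h^2\sum_{g\le r}\psi(g)\le Cr.$$
The term $g=1$ gives $h\le C\sqrt r$. If valleys of depth $\sqrt g$ exist at scale $g$, a spill in one direction has probability at least of order $g^{-1/2}$. On the line the two spills must use the same sites. For $d\ge2$ they can take disjoint routes, which we build with the Harris inequality. Then $\psi(g)\ge c/g$, and the sum diverges.

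Section 2 collects estimates on valleys, and Section 3 proves Theorem 1.3. Section 4 makes the above count precise. Theorems 1.1 and 1.2 are proved in Sections 5 and 6.

From now on $d\ge2$. Positive constants $c,C$ depend only on $d$, unless further dependence is indicated, as in $C_\kappa$ or $c(\theta)$. We set $K_0=\log(1/\kappa)$ and $s_0=K_0+2$.

## 2. Valleys

### 2.1. Costs and depths

For finite $U$, define
$$q_U(A,A')=\max_{a\in A\cap U}P^a_\omega\big(T(A')<T^+(A),\ T(A')\le T(U^c)\big),\qquad D_U=-\log q_U .$$
We call $D_U(A,A')$ the *cost* of going from $A$ to $A'$. Note that $H_U(x)=D_U(x,U^c)$. The following properties are immediate.

- **(P1)** $q_U(A,A')$ increases with $U$ and with $A'$, and $H_U(x)$ increases with $U$.
- **(P2)** $D_U(A,A')$ depends only on the environment in $U\setminus A'$. Altering the environment on $A$ changes it by at most $K_0$.
- **(P3)** If a path of $n$ steps leads from $A$ to $A'$, all its steps being taken from sites of $U$, then $D_U(A,A')\le K_0n$.

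Let $\Delta(r)$ be the smallest median of $H^*(r)$. It is non-decreasing, vanishes for $r<1$, and is at most $C_\kappa r$.

**Lemma 2.1.** *If $A\subset F\subset U$, then*
$$D_U(A,A')\le\max_{z\in F}D_U(A,z)+D_U(F,A').\tag{2.1}$$
*For distinct $x,y$ in a connected set $U$,*
$$P^y_\omega\big(T(A')<T(x),\,T(A')\le T(U^c)\big)\le\min\Big\{\frac{q_U(x,A')}{q_U(x,y)},\frac{q_U(y,A')}{q_U(y,x)}\Big\},\tag{2.2}$$
$$D_U(x,A')\le D_U(x,y)+D_U(y,A')+\log2.\tag{2.3}$$

*Proof.* The strong Markov property gives (2.1) and the first bound in (2.2). For the second bound, consider the first excursion from $y$ that meets $A'\cup\{x\}\cup U^c$.

For (2.3) we may assume $x\notin A'$. An excursion from $y$ that reaches $A'$ either does so before visiting $x$, or goes from $x$ to $A'$ without visiting $y$. By the two bounds in (2.2), the second with $x$ and $y$ exchanged, each possibility has probability at most $q_U(x,A')/q_U(x,y)$. $\square$

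### 2.2. Repeated trials

**Lemma 2.2.** *Let $A$ and $G_0\supset\dots\supset G_J$ be subsets of a finite set $U$, with $A\cap G_0\ne\emptyset$. Suppose that*
$$P\big(D_U(F,G_{j+1})\le a_j\big)\ge p>0$$
*for each $j<J$ and each $F\subset U$ meeting $G_j$. Put $b_j=a_j+K_0+\log|U|$. Then*
$$E\exp\Big(c(p)\,D_U(A,G_J)\Big/\sum_{j<J}b_j\Big)\le2.$$

*Proof.* We grow a set $F$, starting from $A$ at level $t=0$. At level $t$, as long as some $z\in U\setminus F$ has $D_F(A,z)\le t$, add the first such site in a fixed order. This inspects only the environment on $F$, so the environment elsewhere keeps its original law. When the growth stops,
$$\max_{z\in F}D_U(A,z)\le t,\qquad q_U(A,U\setminus F)<|U|e^{-t}.\tag{2.4}$$

Suppose that $F$ now meets $G_j$ but not $G_{j+1}$. By (P2) and (2.1), with conditional probability at least $p$ we have $D_U(A,G_{j+1})\le t+a_j+K_0$. Raise the level by $b_j$ and resume the growth. On the event just described, the second inequality in (2.4) forces the new set to meet $G_{j+1}$.

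Hence $D_U(A,G_J)\le\sum_jN_jb_j$, where the numbers of trials satisfy $P(N_j>k)\le(1-p)^k$. Convexity of the exponential completes the proof. $\square$

For $\rho\ge1$, let $W(\rho)$ be the least $w\ge s_0$ such that
$$E\exp\big(D_{B(y,2\rho)}(A,y)/w\big)\le2\quad\text{whenever }\operatorname{dist}(A,y)\le\rho.\tag{2.5}$$
By (P3), $W(\rho)\le C_\kappa\rho$.

A pair $(\ell,s)$, with $\ell$ a positive integer and $s\ge s_0$, is *admissible* if
$$P\big(D_{B(y,2\ell)}(A,y)\le s\big)\ge3/4\quad\text{whenever }\operatorname{dist}(A,y)\le\ell.$$
The pair $(1,s_0)$ is admissible, and so is $(\ell,s)$ for any $s\ge3W(\ell)$.

### 2.3. The width of deep valleys

We call a scale $m$ *$(h,\theta)$-trapping* if
$$P\Big(P^v_\omega\big(T(B_m^c)<T(0)\big)\le e^{-h}\Big)\ge\theta\quad\text{for all }v\in B_{\theta m}.$$
The next two lemmas assume, for some $M\ge2$ and $\chi\in[1/4,1/2]$, that
$$W(\rho)\le M\rho^\chi\qquad(1\le\rho\le m/2).\tag{2.6}$$
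Their constants do not depend on $M$ or $\chi$.

**Lemma 2.3.** *Assume (2.6), and let $0<\delta\le1/(4\sqrt d)$. There is a deterministic set $\mathcal N\subset B_{2m}$ with $|\mathcal N|\le(C/\delta)^d$ such that, with probability at least $3/4$,*
$$H^*(m)\le\max_{x\in\mathcal N}H_{B_{2m}}(x)+C\delta^{1/8}Mm^\chi .$$

*Proof.* If $\delta m<1$, take $\mathcal N=B_m$. Otherwise we use Kolmogorov's chaining. Let $2^n\le\delta m<2^{n+1}$. For $x\in B_m$, obtain $x_k\in2^k\mathbb Z^d$ by rounding each coordinate down, and put $\mathcal N=\{x_n:x\in B_m\}$.

For $k<n$ there are at most $C(m/2^k)^d$ pairs $(x_k,x_{k+1})$, and $|x_k-x_{k+1}|\le\sqrt d\,2^k$. By (2.5), (2.6) and a union bound, with probability at least $3/4$ all these pairs satisfy
$$D_{B_{2m}}(x_k,x_{k+1})\le CM2^{k\chi}\log(m/2^k).$$
Apply (2.3) successively with $U=B_{2m}$ and $A'=U^c$. The errors add up to at most $CM(\delta m)^\chi\log(1/\delta)\le C\delta^{1/8}Mm^\chi$. $\square$

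**Lemma 2.4.** *Assume (2.6) and $\Delta(m)\ge\theta Mm^\chi$. Put $h=\theta Mm^\chi/6$. There is $\eta=\eta(\theta,d)\in(0,1/8]$ such that*
$$P\big(H(4m)\ge3h,\ D_{B_{4m}}(0,v)\le h\big)\ge\eta\quad\text{for all }v\in B_{4\eta m}.$$
*In particular, $4m$ is $(h,\eta)$-trapping.*

*Proof.* In Lemma 2.3 choose $\delta$ so that $C\delta^{1/8}\le\theta/2$. With probability at least $1/4$, some $x\in\mathcal N$ has $H_{B_{2m}}(x)\ge3h$. Since $B_{2m}\subset B(x,4m)$, translation invariance gives
$$P(H(4m)\ge3h)\ge\frac1{4|\mathcal N|}\ge c(\theta).$$
By (2.5) and (2.6), $P(D_{B_{4m}}(0,v)>h)\le2\exp(-\theta(4\eta)^{-1/4}/6)$. This is below $c(\theta)/2$ for small $\eta$. The last assertion follows from (2.2). $\square$

## 3. Association of hitting probabilities

### 3.1. A monotone representation

In this subsection the $\omega_x$ are only assumed independent. For a function $g$ on $\mathbb Z^d$ and $\zeta\in(0,1)$, put
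$$L_x(g)=\sum_e\omega_x(e)g(x+e),\qquad Q_x^\zeta(g)=\inf\{t:P(L_x(g)\le t)\ge\zeta\}.$$
The quantile $Q^\zeta_x(g)$ is non-decreasing in $\zeta$ and in $g$. It satisfies $Q^\zeta_x(ag+b)=aQ^\zeta_x(g)+b$ for $a\ge0$, and is therefore $1$-Lipschitz for the supremum norm. Let $(\zeta_x)$ be independent and uniform on $(0,1)$.

Fix $\lambda\in(0,1)$. For non-decreasing $1$-Lipschitz maps $F_x$, the system
$$g(x)=\lambda F_x(g)\quad(x\in U),\qquad g=f\ \text{ on }U^c\tag{3.1}$$
has a unique solution, obtained by iteration. The solution is monotone in $f$ and in the maps $F_x$.

**Lemma 3.1.** *The solutions of (3.1) for $F_x=L_x$ and for $F_x=Q_x^{\zeta_x}$ have the same law.*

*Proof.* We replace the maps one at a time, taking $\zeta$ independent of $\omega$. Fix $x$ and condition on the maps at all other sites. Let $g^t$ solve the system on $U\setminus\{x\}$ with the value $t$ prescribed at $x$. Then $\|g^t-g^{t'}\|_\infty\le|t-t'|$.

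Hence $t-\lambda F_x(g^t)$ is strictly increasing in $t$, with a unique zero $\tau$. The solution of (3.1) is $g^\tau$, and
$$\{\tau\le t\}=\{\lambda F_x(g^t)\le t\}.$$
Under the conditioning, $g^t$ is deterministic, so $L_x(g^t)$ and $Q_x^{\zeta_x}(g^t)$ have the same law. The conditional law of $\tau$, and thus of $g^\tau$, is the same for both choices of $F_x$. $\square$

*Proof of Theorem 1.3.* As $\lambda\uparrow1$, the solution of the linear system increases to $u$. The solution of the quantile system increases to a function $\tilde u$, which is non-decreasing in $(\zeta_x)$ and has the law of $u$. The claim now follows from Harris's inequality [9]: bounded non-decreasing functions of independent real variables have non-negative covariance. $\square$

The representation also compares different targets. For $y\in U$, let $u_y(x)=P^x_\omega(T(y)<T(U^c))$.

**Corollary 3.2.** *For $y,z\in U$, any site $x$, any finite set $S$ and $\alpha,\beta>0$,*
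$$P(u_z(x)\ge\alpha\beta)\ge P(u_y(x)\ge\alpha)\,P(u_z(y)\ge\beta),\tag{3.2}$$
$$E\Big[\max_Su_z^\alpha\Big]\ge E\Big[\max_Su_y^\alpha\Big]\,E\big[u_z(y)^\alpha\big].\tag{3.3}$$

*Proof.* Let $g_y,g_z$ solve the quantile systems for the two targets, with the same $(\zeta_x)$. By homogeneity, both $g_z$ and $g_z(y)g_y$ solve the system on $U\setminus\{y,z\}$. Outside this set the first function dominates the second, so it does everywhere. In the limit, $\tilde u_z\ge\tilde u_z(y)\tilde u_y$. Apply Harris's inequality to the two factors. $\square$

### 3.2. Valleys of prescribed shape

**Lemma 3.3.** *Let $m$ be $(h,\theta)$-trapping, with $m,h\ge C(\theta)$. Let $\gamma$ be a curve in $\mathbb R^d$ of length at most $600m$, from a site $y$ to a site $x$. Let $V$ be the set of sites within distance $2m$ of $\gamma$. Then*
$$P\Big(P^y_\omega\big(T(V^c)<T(x)\big)\le e^{-h/2}\Big)\ge c(\theta).$$

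*Proof.* Choose sites $y=z_0,\dots,z_n=x$ within $\sqrt d$ of $\gamma$, with $|z_i-z_{i+1}|\le\theta m$ and $n\le C/\theta$. The balls $B(z_i,m)$ lie in $V$. Thus, in the domain $V$, each event $\{u_{z_{i+1}}(z_i)\ge1-e^{-h}\}$ has probability at least $\theta$. By (3.2), with probability at least $\theta^n$ we have $u_x(y)\ge(1-e^{-h})^n\ge1-e^{-h/2}$. $\square$

## 4. Excursions in two valleys

### 4.1. The main estimates

Let $A\subset U$ be finite and $t\ge0$. From each site of $A$, launch a Poisson number of walks with mean $e^t$, all independent given $\omega$. Stop them at $T^+(A)\wedge T(U^c)$. This family is the *cloud of $A$ in $U$ at level $t$*. Its *range* consists of $A$ and the visited sites of $U$. The cloud is *closed* if none of its walks leaves $U$.

The probability that a cloud consists of prescribed paths is a deterministic constant times the product of the transition probabilities used. This has two consequences.

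- **(I1)** Given one or two clouds, the environment outside their ranges has its original law.
- **(I2)** On the event that their ranges are disjoint, two clouds in the same environment (independent given $\omega$) have the same annealed law as two clouds in independent environments.

For deterministic $F,F'\subset U$ and $s\ge s_0$, put
$$\psi_s(F,F')=E\Big[\big(q_U(F,F')\,q_U(F',F)\big)^{1/s}\Big].$$

**Proposition 4.1.** *Let $A,A'\subset U$. Let $R_t$ and $R'_{t'}$ be the ranges of their clouds at levels $t$ and $t'$, in independent environments. Then for $s\ge s_0$,*
$$\int_0^\infty\!\!\int_0^\infty\mathbb E\big[\psi_s(R_t,R'_{t'});\ R_t\cap R'_{t'}=\emptyset,\ \text{the second cloud is closed}\big]\,dt\,dt'\le Cs^2 .$$

**Proposition 4.2.** *Let $m$ be $(h,\theta)$-trapping with $m,h\ge C(\theta)$, and let $(\ell,s)$ be admissible with $\ell\le m$. Let $F,F'\subset U$ be connected sets of diameter at least $400m$, with*
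$$40m<\operatorname{dist}(F,F')\le80m.$$
*If $U$ contains all sites within $200m$ of $F$, then*
$$\psi_s(F,F')\ge c(\theta)\Big(\frac{\ell h}{ms}\Big)^2.$$

Both proofs use the following fact: walks that all end on one part of the boundary seldom visit sites from which the other part is likely.

**Lemma 4.3.** *Fix $\omega$ and disjoint sets $Z_0,Z_1$ whose union has finite complement. Let $f(z)=P^z_\omega(T(Z_1)<T(Z_0))$. Let $\mu$ be a finite measure, and put $p=\sum_z\mu(z)f(z)$.*

*Consider a Poisson family of walks with intensity $e^t\sum_z\mu(z)P^z_\omega$, stopped on $Z_0\cup Z_1$. Let $N_t$ be the event that none ends in $Z_1$. Let $O_t$ be the maximum of $pe^t$ and the values of $f/(1-f)$ at visited sites. Then for $s\ge2$,*
$$\int_0^\infty E_\omega\big[O_t^{1/s};N_t\big]\,dt\le2s.$$

*Proof.* If $p=0$ then $O_t=0$, so let $p>0$. Let $\tau$ be the first time at which $f/(1-f)\ge a$. A walk from $z$ reaches such a site and ends in $Z_0$ with probability
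$$E^z_\omega[1-f(X_\tau);\tau<\infty]\le a^{-1}E^z_\omega[f(X_\tau);\tau<\infty]\le f(z)/a.$$
The walks ending in $Z_0$ are independent of those ending in $Z_1$. Hence $P_\omega(O_t>ype^t\mid N_t)\le1/y$ for $y\ge1$, and
$$E_\omega[O_t^{1/s};N_t]\le2(pe^t)^{1/s}\exp(-pe^t).$$
The integral of the right side over $\mathbb R$ is $2\Gamma(1/s)\le2s$. $\square$

*Proof of Proposition 4.1.* We may assume $A\cap A'=\emptyset$. By (I2), generate both clouds in one environment, and write $R,R'$ for the ranges. Put $q=q_U(R,R')$ and $q'=q_U(R',R)$. By (I1) and (P2), on $\{R\cap R'=\emptyset\}$,
$$\psi_s(R,R')\le e^2\,\mathbb E\big[(qq')^{1/s}\mid\text{the clouds}\big].$$

Apply Lemma 4.3 to the first cloud with $Z_0=A\cup U^c$ and $Z_1=A'$, taking for $\mu$ the sum of the one-step distributions from $A$. Apply it likewise to the second cloud, with $Z_0$ and $Z_1$ exchanged, so that $f$ becomes $1-f$. Call the resulting maxima $O$ and $O'$. On the event in the proposition, neither cloud meets its set $Z_1$, and
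$$\min_{R'}f\ge\frac1{1+O'}.$$

Let $a\in R$ attain the maximum defining $q$. If $a\notin A$, the strong Markov property gives $f(a)\ge q\min_{R'}f$. If $a\in A$, it gives $p\ge q\min_{R'}f$. Both $f(a)$ and $p$ are at most $O$. The same reasoning applies to $q'$, so
$$q\le O(1+O'),\qquad q'\le O'(1+O).$$

If $O,O'\le1$, multiply these inequalities. If $O'>1$, use the first together with $q'\le1$, and symmetrically if $O>1$. In every case $qq'\le4OO'$. The clouds are independent given $\omega$, so Lemma 4.3 bounds the double integral by $e^2\,4^{1/s}(2s)^2$. $\square$

*Proof of Proposition 4.2.* Choose $o\in F$ within $80m$ of $F'$. For $\rho\in\{120m,160m\}$, consider the shell
$$\Lambda=\{z\in\mathbb Z^d:\ \big||z-o|-\rho\big|<20m\}.$$
The two shells are disjoint subsets of $U$. Each of $F,F'$ has a site within distance $1$ of each of the two spheres $\{|z-o|=\rho\}$. We show, for either shell, that
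$$E\big[q_\Lambda(F,F')^{1/s}\big]\ge c(\theta)\frac{\ell h}{ms}.\tag{4.1}$$
The same argument applies with $F$ and $F'$ exchanged. Using one shell for each direction, the proposition then follows by independence.

*Step 1: geometry.* Since $d\ge2$, a curve $\Gamma$ of length at most $510m$ runs from a site $b\in F'$ to a site of $F$, within distance $1$ of the sphere. Let $z_*$ be its first point at distance $10m$ from $F$. Write $z_*=a+10m\nu$, with $a\in F$ and $|\nu|=1$. Then
$$\operatorname{dist}(a+\tau\nu,F)=\tau\qquad(0\le\tau\le10m).$$

Choose a site $w$ within $\sqrt d$ of $5m\nu$, and let $V$ consist of the sites within $2m$ of the segment $[0,w]$. Let $\pi$ be a lattice path with at most $Cm$ sites that starts at $a$ and follows the segment $[a,a+4m\nu]$ to its end, up to distance $C$.

For $m\ge C$ and $y\in\pi$, the $2\ell$-neighborhood of $y+V$ lies in $\Lambda$, and $\operatorname{dist}(y+w,F)\ge4m$. For the last site $y$ of $\pi$ we also have $\operatorname{dist}(y+V,F)>\ell$.

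*Step 2: sliding a valley against $F$.* For $y\in\pi$, put $x=y+w$. Launch from $y$ a Poisson number of walks with mean $e^t$, stopped on $\{x\}\cup(y+V)^c$. Let $R$ be the set of visited sites. By Lemma 3.3, for $1\le t\le h/2$, with annealed probability at least $c(\theta)$ the family is non-empty and all its walks end at $x$.

Let $\mathcal E_{y,t}$ be the intersection of this event with $\{0<\operatorname{dist}(R,F)\le\ell\}$. Translate one realization of the family along $\pi$. Its distance from $F$ moves from $0$ to more than $\ell$, by steps of size at most $1$. Translation invariance therefore gives
$$\sum_{y\in\pi}\mathbb P(\mathcal E_{y,t})\ge c(\theta)\ell\qquad(1\le t\le h/2).\tag{4.2}$$

On $\mathcal E_{y,t}$, choose $z\in R$ and $z'\in F$ with $|z-z'|\le\ell$. As in (I1), the environment outside $R$ has its original law given the family. By (P2) and admissibility, with conditional probability at least $1/2$,
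$$q_{B(z,2\ell)}(F,R)\ge e^{-s},\qquad q_{B(z',2\ell)}(R,z')\ge e^{-2s}.\tag{4.3}$$

Use Lemma 4.3 with $\mu=\delta_y$, $Z_0=\{x\}$ and $Z_1=F\cup(y+V)^c$. The event $\mathcal E_{y,t}$ implies $N_t$. Since $x\notin B(z',2\ell)$, the second inequality in (4.3) gives $O_t\ge e^{-2s}$. The first then gives
$$q_\Lambda(F,x)\ge e^{-s}\min_R(1-f)\ge\frac{e^{-s}}{1+O_t}\ge\frac{e^{-3s}}{2O_t}.$$
Consequently,
$$\mathbb P(\mathcal E_{y,t})\le C\,E\Big[q_\Lambda(F,x)^{1/s}\,E_\omega\big[O_t^{1/s};N_t\big]\Big].$$
Integrate over $t$, sum over $y\in\pi$, and compare with (4.2). For some deterministic $x\in\pi+w$ we obtain
$$E\big[q_\Lambda(F,x)^{1/s}\big]\ge c(\theta)\frac{\ell h}{ms}.\tag{4.4}$$

*Step 3: continuing to $F'$.* Join $x$ to the segment $[a+5m\nu,z_*]$, follow it to $z_*$, and follow $\Gamma$ back to $b$. The sites within $2m$ of this curve lie in $\Lambda\setminus F$. Define $u_x$ and $u_b$ in the domain $\Lambda\setminus F$. Lemma 3.3 gives $E[u_b(x)^{1/s}]\ge c(\theta)$.

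Let $S$ be the set of neighbors of $F\cap\Lambda$. Considering the first step, we have
$$q_\Lambda(F,x)\le\max_Su_x,\qquad q_\Lambda(F,F')\ge q_\Lambda(F,b)\ge\kappa\max_Su_b.$$
Now (4.1) follows from (4.4) and (3.3) with $\alpha=1/s$. $\square$

### 4.2. Sliding one valley past another

**Corollary 4.4.** *Let $r$ be a positive integer, $h\ge1$ and $v\in B_r$. Suppose that*
$$P\big(H(r)\ge3h,\ D_{B_r}(0,v)\le h\big)\ge\eta.$$
*Take $U=B_{10r}$ and $s\ge s_0$. Let $\psi_s(g)\in[0,1]$ be a lower bound for $\psi_s(F,F')$ over connected $F,F'\subset B_{4r}$ of diameter at least $|v|$ with $g-1<\operatorname{dist}(F,F')\le g$. Then*
$$\eta^2h^2\sum_{g=1}^r\psi_s(g)\le Crs^2.$$

*Proof.* Consider the cloud of $\{0\}$ at a level $t\in[h,2h]$, on the event in the hypothesis. The mean number of its walks that leave $B_r$ is at most $1$. The mean number that visit $v$ and stay in $B_r$ is at least $1/2$. So with annealed probability at least $\eta/8$, the cloud stays in $B_r$ and visits $v$.

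Take two independent such ranges $R,R'$. As $k$ runs from $0$ to $3r$, $\operatorname{dist}(R,R'+ke_1)$ moves from $0$ to at least $r$, by steps of size at most $1$. It therefore visits each interval $(g-1,g]$, $1\le g\le r$. Sum Proposition 4.1 over $A'=\{ke_1\}$, $1\le k\le3r$, with $A=\{0\}$. $\square$

**Corollary 4.5.** *Let $A\subset U$ and $0\in A'\subset V$. Let $x_0,\dots,x_n$ be a lattice path with $x_0\in A$ and $x_k+V\subset U$ for all $k$. Let $R_t$ be the range of the cloud of $A$ in $U$, and let $R'_{t'}$ be that of $A'$ in $V$, in independent environments. Then*
$$\int_0^\infty\!\!\int_0^\infty\mathbb P\big(R_t\cap(x_n+R'_{t'})=\emptyset,\ \text{the second cloud is closed}\big)\,dt\,dt'\le C_\kappa n.$$

*Proof.* The sets $R_t$ and $x_k+R'_{t'}$ meet for $k=0$. At the first $k$ for which they are disjoint they are adjacent, so $\psi_{s_0}\ge\kappa^{2/s_0}\ge e^{-2}$. Sum Proposition 4.1 over $k$. $\square$

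## 5. Proof of Theorem 1.1

We first show that deep valleys attract the sites near them, whatever the law of the environment.

**Lemma 5.1.** *For $\theta\in(0,1)$ there is $\theta'=\theta'(\theta,d,\kappa)>0$ with the following property. If $m$ is large and $P(H(m)\ge\theta\sqrt m)\ge\theta$, then $3m$ is $(h,\theta')$-trapping, with $h=\theta\sqrt m/3$.*

*Proof.* Call $x$ *deep* if $H_{B(x,m)}(x)\ge3h$. Put $U=B_{2m}$. For $0<|v|\le m$, let
$$\mathcal E_v=\{v\text{ is deep},\ D_U(0,v)>h,\ D_U(v,0)>h\}.$$

Let $f(z)=P^z_\omega(T(v)<T(\{0\}\cup U^c))$. Consider the clouds of $0$ and of $v$ in $U$, at levels at most $h/2$, for $\omega\in\mathcal E_v$. By optional stopping, the first visits $\{f\ge1/2\}$ with probability at most $2e^{-h/2}$. The second visits $\{f\le1/2\}$ with probability at most $4e^{-h/2}$, and leaves $B(v,m)$ with probability at most $e^{-h/2}$. If none of these happens, the ranges are disjoint. By (I2) and Corollary 4.5 with $A=A'=\{0\}$ and $V=B_m$,
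$$P(\mathcal E_v)\le C_\kappa|v|/h^2.\tag{5.1}$$

Call a vector $v$ *good* if, with probability at least $\theta^2/4$,
$$P^v_\omega\big(T(U^c)<T(0)\big)\le e^{-2h}.\tag{5.2}$$
By (2.2), inequality (5.2) holds whenever $0$ and $v$ are deep and $\mathcal E_v$ fails. For large $m$, unit vectors are good by (2.2) and (1.1).

We now use the pigeonhole argument of Khintchine's recurrence theorem. Let $k=\lceil2/\theta\rceil$ and let $w$ be a site with $0<|w|\le\delta m$. The number $N$ of deep sites among $0,w,\dots,(k-1)w$ has mean at least $k\theta\ge2$. Hence $E[N(N-1)]\ge k^2\theta^2/2$. So for some $1\le j<k$, the sites $0$ and $jw$ are both deep with probability at least $\theta^2/2$. By (5.1), $jw$ is good if $\delta=\delta(\theta,d,\kappa)$ is small enough.

Any $v\in B_{\delta m/2}$ can be written as $k!\,w+v'$, with $|w|\le\delta m$ and $\|v'\|_1\le dk!$. Thus $v$ is a sum of at most $n=(d+1)k!$ good vectors, with partial sums in $B_m$. By (3.2) in the domain $B_{3m}$, with probability at least $(\theta^2/4)^n$,
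$$u_0(v)\ge(1-e^{-2h})^n\ge1-e^{-h}.\qquad\square$$

*Proof of (a).* If (a) fails, there are $\theta>0$ and an infinite set $\mathcal M$ of integers such that $P(H(m)\ge\theta\sqrt m)\ge\theta$ for $m\in\mathcal M$. Choose large $m_1,\dots,m_n\in\mathcal M$ with $m_{i+1}\ge2m_i$. Put $v=1200m_ne_1$. Then choose $r\in\mathcal M$ so large that $r\ge|v|$ and $h:=\theta\sqrt r/3\ge K_0|v|$.

By (P3), Corollary 4.4 applies with $\eta=\theta$. By Lemma 5.1 and Proposition 4.2 with $(\ell,s)=(1,s_0)$, we may take
$$\psi_{s_0}(g)=c(\theta,\kappa)/m_i\qquad(120m_i<g\le240m_i).$$
These ranges of $g$ are disjoint. We obtain $c(\theta,\kappa)\,n\,r\le C_\kappa r$, which is false for large $n$. $\square$

*Proof of (b).* It suffices to show that
$$\liminf_{m\to\infty}\Delta(m)/\sqrt m=0.\tag{5.3}$$
Indeed, $E^0_\omega T(B_m^c)\le|B_m|e^{H^*(m)}$. So for $n=\lceil2|B_m|e^{\Delta(m)}\rceil$ we have $\mathbb P(\max_{k\le n}|X_k|>m)\ge1/4$. Along a sequence realizing (5.3), $(\log n)^2=o(m)$.

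Suppose instead that $\Delta(m)\ge\theta\sqrt m$ for all $m\ge m_0$. In the rest of this proof, constants may depend on $\kappa,\theta,m_0$. Fix $r\ge1$ and put
$$w=\sup_{1\le\rho\le r}W(\rho)/\sqrt\rho\in[2,\infty).$$
We bound $w$ independently of $r$.

*Step 1: a set that is hard to leave.* Let $C\log^4w\le m\le r$, with $C$ large, and let $h=c\sqrt m/\log w$, with $c$ small. We claim that some non-empty $A'\subset B_{2m}$ satisfies
$$P\big(D_{B_{2m}}(A',B_{2m}^c)\ge h\big)\ge1/2.\tag{5.4}$$
Lemma 2.3, with $M=w$ and $\delta$ a small multiple of $w^{-8}$, provides a site $x$ with
$$P\big(H_{B_{2m}}(x)\ge\theta\sqrt m/2\big)\ge w^{-C'}.$$
If (5.4) failed for every $A'$, we could apply Lemma 2.2 with $A=\{x\}$, $U=G_0=B_{2m+1}$ and $G_1=U\setminus B_{2m}$. It would bound the same probability by $2\exp(-c'\sqrt m/(h+C'\log m))$. The two bounds are incompatible if $c$ is small and then $C$ is large. Increasing $C$, we also ensure $h\ge2\log|B_{2m}|$.

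*Step 2: halving a distance.* Let $1\le\rho\le r$ and $U=B(y,2\rho)$. Let $F\subset U$ meet $B(y,\rho)$. We claim that $D=D_U(F,B(y,\rho/2))$ satisfies
$$ED\le C\sqrt\rho\,\log^2w.\tag{5.5}$$
For $\rho=O(\log^4w)$ this follows from (P3). Otherwise use Step 1 with $m=\rho/10$. Translate $A'$ so that it contains $0$, and let $V\subset B_{4m}$ be the corresponding translate of $B_{2m}$.

For $t'\le h/2$, the cloud of $A'$ in $V$ is closed with annealed probability at least $1/(2e)$. For $0\le t\le D-\log|U|$, the range of the cloud of $F$ misses $B(y,\rho/2)\supset y+V$ with quenched probability at least $1/e$. Apply Corollary 4.5 along a path of at most $d\rho$ steps from $F$ to $y$ inside $B(y,\rho)$. It gives
$$h\,E(D-\log|U|)^+\le C\rho,$$
which implies (5.5).

*Step 3: conclusion.* Apply Lemma 2.2 with $G_j=B(y,2^{-j}\rho)$, using (5.5) and Markov's inequality. This yields $W(\rho)\le C\sqrt\rho\log^2w$ for $1\le\rho\le r$. Hence $w\le C\log^2w$, and $w$ is bounded uniformly in $r$.

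So (2.6) holds for every $m$, with $\chi=1/2$ and a fixed $M$. By Lemma 2.4, $P(H(4m)\ge\theta\sqrt m/2)$ stays bounded away from zero. This contradicts (a), and proves (5.3). $\square$

## 6. Proof of Theorem 1.2

Symmetry is used only in the following lemma, which bounds crossing costs by depths.

**Lemma 6.1.** *Under (1.2), for $\rho\ge1$,*
$$W(\rho)\le C\sum_{j\ge0}\Delta(2^{-j}\rho)+C_\kappa\log^2(2\rho).$$

*Proof.* The $\mathcal G$-orbit of a unit vector sums to zero and spans $\mathbb R^d$. By compactness there is $\alpha\in(0,1]$ such that $\max_{g\in\mathcal G}g\nu\cdot\nu'\ge\alpha$ for all unit vectors $\nu,\nu'$. There are finitely many possible groups, so $\alpha$ can be chosen to depend only on $d$.

We apply Lemma 2.2 with $U=B(y,2\rho)$ and $G_j=B(y,\rho_j)$, where $\rho_j=(1-\alpha^2/4)^j\rho$, stopping when $\rho_J<1$. Let $F$ meet $G_j$ but not $G_{j+1}$. Choose $a\in F\cap G_j$ and put $\sigma=|a-y|$. If $\sigma<2/\alpha$, then $D_U(F,G_{j+1})\le C_\kappa$ by (P3).

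Otherwise let $V=B(a,\alpha\sigma/2)$. An exit site $z$ of $V$ satisfies $\alpha\sigma/2\le|z-a|\le\alpha\sigma$. If also $(z-a)\cdot(y-a)\ge\alpha\sigma|z-a|$, then
$$|z-y|^2\le(1-\alpha^2/2)\sigma^2,$$
so $z\in G_{j+1}$. The images of these sites under $\mathcal G$, acting about $a$, cover all exit sites. The event $\{\max_VH_V\le\Delta(\rho_j)\}$ is invariant under this action and has probability at least $1/2$. Hence with probability at least $1/(2|\mathcal G|)$,
$$\max_VH_V\le\Delta(\rho_j)\quad\text{and}\quad P^a_\omega\big(X_{T(V^c)}\in G_{j+1}\big)\ge1/|\mathcal G|.$$

On this event, decomposing at the last visit to $F$ before leaving $V$ gives
$$1/|\mathcal G|\le|V|\,e^{\Delta(\rho_j)}\,q_U(F,G_{j+1}).$$
So Lemma 2.2 applies with $a_j=\Delta(\rho_j)+C_\kappa\log(2\rho)$ and $J\le C\log(2\rho)$. The claim follows since $\Delta$ is non-decreasing. $\square$

**Proposition 6.2.** *Under (1.1) and (1.2), there are $\chi=\chi(d)\in[1/4,1/2)$ and $M=M(d,\kappa)$ such that $\Delta(r)\le Mr^\chi$ whenever $r$ is a power of $2$.*

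*Proof.* We will choose a small $\theta$ and then a large power of two $K$, both depending only on $d$. We then choose $\chi\in[1/4,1/2)$ with
$$K^{1-2\chi}\le2,\tag{6.1}$$
and finally $M$ large. The constants below are uniform in $\chi$, $K$ and $M$.

Suppose that $r$ is the least power of $2$ with $\Delta(r)>Mr^\chi$. Since $\Delta(r)\le C_\kappa r$, the choice of $M$ makes $r/K$ as large as we wish. By minimality of $r$ and Lemma 6.1,
$$W(\rho)\le C_1M\rho^\chi\qquad(1\le\rho\le r/2).$$
Lemma 2.4 shows that the hypothesis of Corollary 4.4 holds at radius $4r$. Here $h=Mr^\chi/6$, $\eta=\eta_0(d)$ and $v=\lfloor\eta_0r\rfloor e_1$. Thus for every $s\ge s_0$,
$$M^2r^{2\chi}\sum_{g=1}^{4r}\psi_s(g)\le Crs^2.\tag{6.2}$$
We distinguish two cases, according to the depths at the powers of two $m\in[r/K,r/2]$.

*Case 1: $\Delta(m)\le\theta Mm^\chi$ for some such $m$.* Then
$$\Delta(2^{-j}m)\le\min(\theta,2^{-j/4})Mm^\chi\le\sqrt\theta\,2^{-j/8}Mm^\chi.$$
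By Lemma 6.1, for large $M$ the pair $(m,s)$ is admissible with $s=C\sqrt\theta Mm^\chi$. Between two sets at distance at most $m$, both costs are then at most $s$ with probability at least $1/2$. So we may take $\psi_s(g)=e^{-2}/2$ for $g\le m$. Now (6.2) and (6.1) give
$$1\le C_2\theta\,(r/m)^{1-2\chi}\le2C_2\theta.$$
We fix $\theta=1/(4C_2)$, which excludes this case.

*Case 2: $\Delta(m)>\theta Mm^\chi$ for all such $m$.* By Lemma 2.4, each scale $4m$ is $(\theta Mm^\chi/6,\eta)$-trapping, where $\eta$ now depends only on $d$. Take the admissible pair $\ell=r/K$, $s=3C_1M\ell^\chi$. If $1600m\le|v|$, Proposition 4.2 allows us to take
$$\psi_s(g)=c\,(\ell/m)^{2-2\chi}\qquad(160m<g\le320m).$$
By (6.1), each such range contributes at least $c\ell(\ell/m)^{1-2\chi}\ge c\ell/2$ to the sum in (6.2). The ranges are disjoint, and there are at least $\log_2K-C$ of them. Therefore
$$\log_2K-C\le C_3(r/\ell)^{1-2\chi}\le2C_3.$$
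This fails for $K$ large, so no such $r$ exists. $\square$

*Proof of Theorem 1.2.* By Proposition 6.2 and Lemma 6.1, $W(\rho)\le C_\kappa\rho^\chi$ for all $\rho\ge1$. Let
$$D(x,y)=-\log P^x_\omega\big(T(y)<T^+(x)\big),\qquad D^*(r)=\max_{x,y\in B_r}D(x,y).$$
By (2.5),
$$P(D^*(r)>t)\le Cr^{2d}\exp(-c_\kappa t\,r^{-\chi}).\tag{6.3}$$
Put $\varepsilon=(1/2-\chi)/2$.

Since $H^*(r)\le D^*(r+1)$, the Borel–Cantelli lemma gives $H^*(r)=O(r^\chi\log^2r)$ almost surely. This proves the first assertion.

Next, $E^0_\omega T(B_r^c)\le|B_r|e^{H^*(r)}$. Markov's inequality and Borel–Cantelli give $\log T(B_r^c)\le r^{1/2-\varepsilon}$ for all large integers $r$, almost surely. The second assertion follows, because $(2+\varepsilon)(1/2-\varepsilon)<1$.

For the local times, let $\lambda=1-1/n$ and $G(x,y)=\sum_k\lambda^kP^x_\omega(X_k=y)$. Then $\sum_yG(x,y)=n$. The strong Markov property gives
$$\frac1{G(y,y)}=1-E^y_\omega\lambda^{T^+(y)}\ge e^{-D(y,0)}\big(1-E^0_\omega\lambda^{T(y)}\big).$$
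Since $G(0,y)=G(y,y)E^0_\omega\lambda^{T(y)}$, this reads
$$G(y,y)\le G(0,y)+e^{D(y,0)}.$$

Take $r=(\log n)^{2+\varepsilon}$. By (6.3), for large $n$ we have $D^*(r)\le\frac12\log n$ outside an event of probability at most $1/|B_r|$. On that exceptional event we use $G(y,y)\le n$. Summing over $y\in B_r$ and using translation invariance,
$$|B_r|\,EG(0,0)\le2n+\sqrt n\,|B_r|.$$
Finally, $\lambda^n\ge1/4$, so for every $x$,
$$\mathbb E\,\xi(n,x)\le4EG(0,x)\le4EG(x,x)\le C_\kappa\,n(\log n)^{-d(2+\varepsilon)}.\qquad\square$$
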